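\documentclass{article}
\usepackage[a4paper,width=150mm,top=25mm,bottom=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,parskip,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\ff}{\mathbb{F}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\tmf}{\mathit{tmf}}
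\newcommand{\TMF}{\mathit{TMF}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{Connective summands of height two in \(MString\) at the prime \(2\)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Using Real homotopy theory we show that the \(2\)-completion of \(MString\), with no chromatic localization and no extension of scalars, has infinitely many summands which are suspensions of a connective form of \(\TMF_0(3)\).
They are indexed by monomials in the Pontryagin classes.
The first one begins in dimension \(16\), as predicted by Mahowald and Rezk.
The main step is a \(C_2\)-equivariant section of the Ando-Hopkins-Rezk orientation after tensoring with an eight-cell complex.
\end{abstract}

\section*{Introduction}
The Ando-Hopkins-Rezk orientation \cite{AHR}
\[\tau_W:MString\longrightarrow \tmf\]
is expected to begin a splitting of \(MString\) at the prime \(2\), in analogy with the splitting of \(MSpin\) by Anderson, Brown, and Peterson \cite{ABP}.
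Most of the evidence is algebraic.
Bahri and Mahowald \cite{BM} showed that \(H^*\tmf\) is a summand of \(H^*MString\), and Pengelley \cite{Pen} that all of \(H^*MString\) is induced from \(\cA(2)\).
In low degrees the next piece looks like the \(16\)-fold suspension of a connective form of \(\TMF_0(3)\), and Mahowald and Rezk \cite[\S7]{MR} proposed it as the next summand; see also \cite{GM,DM}.

Less is known about spectra.
The orientation is surjective in homotopy \cite{Dev1}, and a section would follow from conjectures of Devalapurkar \cite{Dev2}.
Laures and Schuster \cite{LS} split \(MString\) \(K(2)\)-locally after tensoring with an auxiliary ring spectrum.
The work closest to ours is that of Tokic \cite{Tok}.
He obtains a \(K(2)\)-local splitting over a finite extension of the sphere, and finds in it \(\Sigma^{16}\TMF_0(3)\), detected by the fourth Pontryagin class.
We know of no summands of the \(2\)-complete \(MString\) itself in the literature, other than Eilenberg-MacLane spectra.

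In this paper we split off the Mahowald-Rezk summand, together with infinitely many of its suspensions.
Let \(\cJ\) be the set of classes \(P=p_4P'\), where \(P'\) is a monomial in \(p_4^2,\,p_8^4,\,p_{12}^4,\,p_{16}^4,\ldots\), and let \(|P|\) be the cohomological degree.

\begin{theoremalph}\label{thmA}
There is a connective indecomposable spectrum \(M\) with \(L_{K(2)}M\simeq L_{K(2)}\TMF_0(3)\), and a map of \(2\)-complete spectra
\[MString\longrightarrow\bigoplus_{P\in\cJ}\Sigma^{|P|}M\]
which admits a section.
The projection indexed by \(P\) pulls the bottom mod \(2\) cohomology class back to \(P\) times the Thom class.
The spectrum \(M\) is a summand of the \(\tmf\)-module of Construction~\ref{cons:M}, and
\[H^*M\cong \cA/\!/\cA(2)\ \oplus\ \Sigma^4\cA\otimes_{\cA(2)}N_9\]
for a cyclic \(\cA(2)\)-module \(N_9\) of dimension nine.
\end{theoremalph}

So there are summands beginning in dimensions \(16,48,80,\ldots\), and their number grows like a partition function.
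The first accounts for all \(\cA\)-module generators of \(H^*MString\) in degrees \(1\) to \(31\).
There are several connective forms of \(\TMF_0(3)\) \cite{DM}, and the cohomology of \(MString\) dictates which can occur.

The difficulty is to map \emph{into} \(MString\), which is not known to be a \(\tmf\)-module.
We use the following substitute.

\begin{theoremalph}\label{thmB}
There is a \(C_2\)-spectrum \(X\) with eight cells such that \(\tmf\otimes X\simeq\tmf_1(3)\), with its usual \(C_2\)-action, and such that after \(2\)-completion the map
\[\tau_W\otimes X:MString\otimes X\longrightarrow \tmf_1(3)\]
admits a \(C_2\)-equivariant section.
\end{theoremalph}

We do not construct a section of \(\tau_W\) itself, and we do not determine the complement in Theorem~\ref{thmA}.
Our argument uses that the \(\tmf\)-module containing \(M\) differs from the homotopy orbits \(\tmf_1(3)_{hC_2}\) by a single Eilenberg-MacLane spectrum.
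To reach \(\tmf\) one would have to descend further along \(Q_8/C_2\), and we cannot control those obstructions.

Here is a sketch of the proof.
Anderson, Brown, and Peterson use the Pontryagin classes other than the first; we use those other than the first three.
Setting them to zero defines a rational section of \(\tau_W\).
It preserves integral homology by a divided power argument, and it is integral in \(v_1\)-periodic bordism by Tokic's calculation of three cannibalistic classes.
The Adams \(E_2\)-term for maps into \(MString\otimes X\) is, in positive filtration, the cohomology of a vector bundle on \(\mathbb{P}^2\).
The two integrality statements show that the obstruction in \(H^1\) vanishes, and the vanishing of Real homotopy in degrees \(m\rho-1\) shows that there is no other.
This proves Theorem~\ref{thmB}, with control over homology.
We then obtain maps \(\tmf_1(3)_{hC_2}\to \Sigma^{-|P|}MString\), extend them over the Eilenberg-MacLane spectrum for degree reasons, and detect them with an \(e\)-invariant.

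\subsection*{Notation and Conventions}
We write \(R=MString\), \(B=BString\), \(k=\tmf_1(3)\), and \(H=H\ff_2\).
Spectra are \(2\)-localized in \S\ref{sec:pont} and \(2\)-completed elsewhere.
Homology has \(\ff_2\)-coefficients, and \(F_*Y\) denotes integral homology modulo torsion.
We let \(\cE\subset\cA(2)\) be the exterior algebra on \(Q_0,Q_1,Q_2\), so that \(H^*\tmf=\cA/\!/\cA(2)\) and \(H^*k=\cA/\!/\cE\) \cite{Mat}.
If the \(Q_0\)-homology of \(H_*Y\) is even, it equals \(F_*Y/2\).

A \(C_2\)-spectrum is a spectrum with a (Borel) \(C_2\)-action.
We write \(\sigma\) for the sign representation and \(\rho=1+\sigma\), and call a class in \(\pi_{m\rho}\) \emph{Real}.
The action on \(R\), \(\tmf\), and \(H\) is trivial.
On \(MU\) it is complex conjugation, and \(k\) is the Real oriented \(\mathbb{E}_\infty\)-\(\tmf\)-algebra of \cite{HM}.
Since \(8\sigma\) has a string structure, there is an equivariant \(R\)-linear equivalence \(\Sigma^{8\rho}R\simeq\Sigma^{16}R\).

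\subsection*{Outline}
In \S\ref{sec:hom} we describe \(H_*R\) and its Margolis homology.
In \S\ref{sec:pont} we construct the rational section and prove the two integrality statements.
In \S\ref{sec:real} we state a realization criterion and deduce Theorem~\ref{thmB}, and in \S\ref{sec:summands} we prove Theorem~\ref{thmA}.
The proof of the criterion is in Appendix~\ref{sec:app}.

\section{The homology of \(MString\)}\label{sec:hom}

\subsection{Generators and an algebraic section}
Let \(\alpha(n)\) be the number of ones in the binary expansion of \(n\).
By Stong \cite{Sto}, the map \(H^*BO\to H^*B\) is onto,
\[H^*B=\ff_2[w_n\mid\alpha(n-1)\geq3],\]
and the Chern classes generate the subalgebra \(\ff_2[c_n\mid \alpha(n-1)\geq2]\) of \(H^*BU\langle6\rangle\).
We identify \(H_*R\) with \(H_*B\) by the Thom isomorphism, which is multiplicative and \(\cA(2)\)-linear.

Let \(b_n\) be the usual generators of \(H_*BO\), and define \(z_n\) by
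\[b(x)=1+\sum_{n\geq1}b_nx^n=\prod_{n\geq1}AH(z_nx^n),\]
where \(AH\) is the Artin-Hasse exponential.
The \(z_n\) of odd degree are primitive, and \(H_*BO\) is the tensor product of the Witt vector Hopf algebras \(\ff_2[z_m,z_{2m},\ldots]\) for odd \(m\) \cite{Bak}.
Its Dieudonn\'e module is cyclic in each degree, so a sub-Hopf algebra is determined by its Poincar\'e series.
With \(e(n)=\max(0,4-\alpha(n))\), a comparison of series gives
\[H_*B=\ff_2\big[z_n^{2^{e(n)}}\big],\qquad
\cC:=\mathrm{im}\big(H_*BU\langle6\rangle\to H_*B\big)=\ff_2\big[z_n^{2^{\max(1,e(n))}}\big].\]
Put
\[L=\ff_2[z_1^8,z_3^4,z_7^2,z_{15},z_{31},\ldots],\qquad N=H_*B\otimes_L\ff_2 .\]

\begin{lemma}[\cite{BM,Pen}]\label{lem:alg}
The algebra \(L\) is a subcomodule of \(H_*R\), and \(\tau_W\) maps it isomorphically to \(H_*\tmf\).
The Thom diagonal induces an isomorphism of comodule algebras \(H_*R\cong H_*\tmf\otimes N\).
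Hence comodule maps \(Y\to H_*R\) correspond, by composition with \(H_*R\to N\), to \(\cA(2)\)-linear maps \(Y\to N\).
\end{lemma}
\begin{proof}
Mahowald's double loop map \(\Omega^2S^3\to BO\) has Thom spectrum \(H\) \cite{Mah}.
Its image in homology is \(\ff_2[z_1,z_3,z_7,\ldots]\), and the Thom class sends \(z_{2^i-1}\) to the conjugate Milnor generator \(\zeta_i\) \cite[III]{BMMS}.
The intersection of this image with \(H_*B\) is \(L\).
So \(L\) is a subcomodule of both \(H_*B\) and \(H_*R\), and maps isomorphically to \(H_*\tmf=\ff_2[\zeta_1^8,\zeta_2^4,\zeta_3^2,\zeta_4,\ldots]\).
The map \(H_*R\to H_*\tmf\otimes N\) is a map of free \(L\)-modules which is an isomorphism on generators.
The last claim is change of rings.
\end{proof}

We write \(s:H_*\tmf\to H_*R\) for the inverse isomorphism onto \(L\).

\subsection{Margolis homology}
For \(Y\) one of \(H_*B\), \(H_*\tmf\), \(N\), \(\ff_2\), let \(\cC_Y\subset Y\) be the image of \(\cC\).
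It lies in even degrees and is killed by the \(Q_j\).

\begin{proposition}\label{prop:marg}
Each pair \((Y,\cC_Y)\) is a direct sum of pairs in which the first term is a finite \(\cE\)-module.
For \(j=0,1,2\) the \(Q_j\)-homology of \(Y\) is spanned by \(\cC_Y\).
\end{proposition}
\begin{proof}
Fix \(j\) and let \(d=2^{j+1}-1\).
We have \(Q_jb(x)=x^{d+1}b'(x)\).
Dividing by \(b(x)\) and comparing coefficients gives, for \(n>d\),
\begin{equation}\label{eq:Q}
\sum_{2^c\mid n}z_{n/2^c}^{2^c-1}\,Q_jz_{n/2^c}=z_{m'}^{2^a},\qquad\text{where }n-d=2^am'\text{ with }m'\text{ odd}.
\end{equation}
The generators of \(H_*B\) with \(\alpha(n)\leq3\) are squares in \(H_*BO\), so they are cycles.

Give \(z_n\) the weight \(2^{\lfloor\log_2n\rfloor}\).
If \(\alpha(n)\geq4\), then \(n\) and \(n-d\) lie between the same powers of two, so \eqref{eq:Q} shows inductively that \(Q_j\) preserves weight.
The weight spaces are finite, and \(L\), \(N\), and the subspaces \(\cC_Y\) inherit the grading.
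This proves the first claim.
By Lemma~\ref{lem:alg} the other modules are retracts of \(H_*B\), so it suffices to prove the second claim for \(H_*B\).

For even \(n>d\) we have
\begin{equation}\label{eq:alpha}
\alpha(n-d)=\alpha(n-2^{j+1})+1\geq\alpha(n).
\end{equation}
Consider the odd \(m\) with \(\alpha(m)\geq4\).
Call \(m\) \emph{paired} if \(\alpha(m+d)\geq4\), and \emph{unpaired} otherwise.
By \eqref{eq:Q} and \eqref{eq:alpha} we may replace the paired generators \(z_m\) by the elements \(Q_jz_n\), for \(n\) even with \(\alpha(n)\geq4\).
Each factor \(\ff_2[z_n,Q_jz_n]\) has homology \(\ff_2[z_n^2]\).

For unpaired \(m\) we have \(Q_jz_m=z_{m'}^{2^a}\), where \(m=2^am'+d\) and \(a\geq1\).
Put \(m_i=2^im'+d\), so that \(m_{i+1}=2m_i-d\).
By \eqref{eq:alpha} the sequence \(\alpha(m_i)\) is nondecreasing, and \(m=m_a\) being unpaired says that \(\alpha(m_{a-1})\leq3<\alpha(m_a)\).
Thus \(m'\) determines \(m\).
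Also \(\alpha(m'+d)\leq3\), so \(m'\) is not paired.
The remaining factor of \(H_*B\) is therefore the Koszul complex on powers of distinct variables of a polynomial subalgebra of \(\cC\).
Its homology is a quotient of that subalgebra.
\end{proof}

Let \(\cO=\Ext_\cE(\ff_2,\ff_2)=\ff_2[v_0,v_1,v_2]\).
For nonempty \(I\subset\{0,1,2\}\), let \(\cO_I\) be obtained by inverting \(v_i\) for \(i\in I\), and put \(\cP_I(Y)=\cO_I\otimes_\cO\Ext_\cE(\ff_2,Y)\).

\begin{corollary}\label{cor:bundle}
For \(Y\) as above, \(\cP_I(Y)\) is a projective \(\cO_I\)-module generated by \(\cC_Y\).
\end{corollary}
\begin{proof}
We may replace \(Y\) by a finite summand.
The Ext groups are the homology of \(Y\otimes\cO\) under \(\sum v_jQ_j\).
As in \cite{BGG}, we view this as a two-periodic complex of vector bundles on \(\mathbb{P}^2\).
The points where the homology of the fiber is not spanned by \(\cC_Y\) form a closed set, stable under the \(\mathbb{G}_m\)-action given by the grading.
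It contains none of the three fixed points by Proposition~\ref{prop:marg}, so it is empty.
In particular no fiber has odd homology.
The ranks of the two differentials then have constant sum, so both are constant by semicontinuity.
The claim follows.
\end{proof}

\subsection{Low degrees}
The dual \(N^*\subset H^*B\) consists of the classes vanishing on the ideal generated by \(z_1^8,z_3^4,\ldots\).
As these elements are primitive, \(N^*\) contains all squares.
It also contains
\[q=w_{20}+w_8w_{12},\]
since both terms take the value \(1\) on \(z_1^8z_3^4\).

\begin{lemma}\label{lem:low}
As an \(\cA(2)\)-module, \(N^*=\ff_2\{1\}\oplus\ff_2\{w_8^2\}\oplus\cA(2)q\oplus N^{\geq32}\).
The module \(\cA(2)q=:\Sigma^{20}N_9\) has one class in each of the degrees \(20,22,23,24,26,27,28,29,30\), and \(Sq^4Sq^4q=w_{14}^2\).
\end{lemma}
\begin{proof}
The generators of \(N\) of degree at most \(31\) lie in degree \(16\) and in the nine listed degrees, one in each.
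In \(H^*B\) we have \(Sq^iw_n=\binom{n-1}{i}w_{n+i}\) for \(i<8\), and the groups in degrees \(9,10,11,13,17,18,19,21,25,33\) vanish.
Hence \(\cA(2)\) kills \(w_8^2\), and the submodules generated by \(w_8\) and \(w_{20}\) have bases
\[w_8,w_{12},w_{14},w_{15}\qquad\text{and}\qquad w_{20},w_{22},w_{23},w_{26},w_{27},w_{29}.\]
So \(\cA(2)q\) vanishes above degree \(30\) and is nonzero in the degrees of the second list.
Finally \(Sq^4q=w_{12}^2\), \(Sq^4w_{12}^2=w_{14}^2\), and \(Sq^2w_{14}^2=w_{15}^2\).
\end{proof}

\section{The Pontryagin section}\label{sec:pont}
In any cohomology theory with Pontryagin classes, we write \(\pp\) for the closed ideal generated by the \(p_j\) with \(j\geq4\).

\subsection{Integral homology}
\begin{proposition}\label{prop:integral}
The orientation maps the annihilator \(\pp^\perp\subset H_*(R;\qq)\) isomorphically to \(H_*(\tmf;\qq)\).
The inverse \(s_\qq\) carries \(F_*\tmf\) into \(F_*R\), and reduces mod \(2\) to the map induced by \(s\) on \(Q_0\)-homology.
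\end{proposition}
\begin{proof}
Consider the map \(S^2\wedge S^2\wedge\mathbb{CP}^\infty\to B\) classifying the product of the three reduced Hopf bundles.
The image of the cell of dimension \(4n\), \(n\geq2\), is a primitive class on which \(p_n\) takes the value \(\pm2(2n-1)\).
Rescale it to a primitive \(\mu_n\in F_{4n}B\) with \(\langle p_n,\mu_n\rangle=2\).
The classes \(p_2\equiv w_4^2\) and \(p_3\equiv w_6^2\) vanish mod \(2\), so \(\mu_2\) and \(\mu_3\) are not divisible by \(2\).
They therefore reduce to \(z_1^8\) and \(z_3^4\).

Let \(\Gamma\) be the divided power algebra over \(\zz_{(2)}\) on \(y\) and \(y'\), and write
\[\log(1+2yt^2+2y't^3)=\sum_{j\geq1}(-1)^{j-1}2^j(j-1)!\,\frac{(yt^2+y't^3)^j}{j!}=\sum_{n\geq2}2\lambda_nt^n .\]
Then \(\lambda_2=y\) and \(\lambda_3=y'\), while for \(n\geq4\) the element \(\lambda_n\) is twice an element of the augmentation ideal of \(\Gamma\).
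Hence
\[\gamma=\exp\Big(\sum_{n\geq2}\lambda_n\mu_n\Big)\]
lies in \(F_*B\,\widehat\otimes\,\Gamma\) and is congruent to \(\exp(y\mu_2+y'\mu_3)\) mod \(2\).
It is group-like, so pairing with it is a ring map.
This ring map sends \(\sum p_nt^n\) to \(1+2yt^2+2y't^3\), and thus kills \(\pp\).

The coefficient of \(y^ay'^b/a!b!\) in \(\gamma\) is therefore an integral class in \(\pp^\perp\) congruent to \(\mu_2^a\mu_3^b\).
The classes \(\zeta_1^{8a}\zeta_2^{4b}\) are a basis of the \(Q_0\)-homology of \(\tmf\), so these coefficients map to a basis of \(F_*\tmf\).
They span \(\pp^\perp\) by a dimension count.
\end{proof}

\begin{lemma}\label{lem:p5}
The class \(p_5\in H^{20}(B;\zz_{(2)})\) is uniquely divisible by \(2\), and \(p_5/2\) reduces to \(q\).
\end{lemma}
\begin{proof}
We have \(p_5\equiv w_{10}^2=0\) and \(H^{19}B=0\).
The class \(p_5/2\) takes the value \(1\) on \(\mu_5\) and \(2\) on \(\mu_2\mu_3\).
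Its reduction is thus the nonzero class of the two-dimensional group \(H^{20}B\) which vanishes on \(z_1^8z_3^4\).
\end{proof}

\subsection{Cannibalistic classes}
Let \(E\) be the Morava \(E\)-theory of the curve \(y^2+y=x^3\) over \(\ff_4\), with residue theory \(K\) and stabilizer group \(\mathbb{G}\).
Let \(\zeta\) generate \(\ff_4^\times\), and let \(|g|\in\zz_2^\times\) be the determinant of \(g\in\mathbb{G}\).
Define \(\theta^g\in E^0B\) by \(g.\tau_W=\tau_W\theta^g\).
We use the following results of \cite[\S2]{Tok}.
\begin{enumerate}
\item \(K^0BSpin=\ff_4[\![p_1,p_2,\ldots]\!]\) injects into \(K^0B\).
Here \(p_j\) is the \(j\)th elementary symmetric function of the classes \(y_i=-x_i\bar x_i\), where the \(x_i\) are the Chern roots.
\item \(K_0R\cong C^0(\zz_2^\times,K_0BSpin)\), where \(m(1)\) is the image of \(m\) under the Thom isomorphism and the projection to \(BSpin\).
There are units \(\chi^g\in K^0BSpin\) with \((g.m)(1)=g.(m(1/|g|)\smallfrown\chi^{g^{-1}})\), and \(\theta^g\) reduces to \(\chi^g\) if \(|g|=1\).
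\item There are \(g_1,g_2,g_3\in\mathbb{G}\) of determinant one, acting on the coordinate by \(z\mapsto z+O(z^8)\), such that \(\chi^{g_a}=\prod_il_a(y_i)\) with
\[l_1\equiv1+y+y^2+y^3,\qquad l_2\equiv1+\zeta y+\zeta^2y^2+y^3,\qquad l_3\equiv1+y^3\pmod{y^4}.\]
\end{enumerate}
The elements in (3) are \([i,\alpha]\), \([j,\alpha]\), and \(\alpha^2\) in the notation of \cite{Tok}.
We have rewritten the series computed there in terms of \(y=z^2+z^5+O(z^{11})\).

\begin{proposition}\label{prop:dense}
The classes \(\theta^g\) and the ideal \(\pp\) span a dense \(E_0\)-submodule of \(E^0B\).
\end{proposition}
\begin{proof}
The group acts on \(y\) by power series without constant term, so it preserves \(\pp\).
Let \(U\) be the closed span of the \(\chi^g\) with \(|g|=1\) in \(K^0BSpin/\pp=\ff_4[\![p_1,p_2,p_3]\!]\).
By the cocycle identity, \(U\) is stable under the operators
\[A_a(f)=\chi^{g_a}\cdot g_a(f)-f.\]
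Give \(p_j\) weight \(j\).
Since \(g_a(y)=y+O(y^5)\), the operator \(g_a-1\) raises weight by at least \(4\).
So the leading terms of \(A_1\), \(A_2+\zeta A_1\), and \(A_3\) are multiplication by
\[p_1,\qquad p_2+p_1^2,\qquad p_3+p_1p_2+p_1^3.\]
These generate the associated graded ring, and \(1\in U\).
Hence \(U\) is everything.

By Nakayama's lemma and duality, it remains to show that a class \(m\in K_0R\) which pairs to zero with \(\tau_W\pp\) and with all \(g.\tau_W\) is zero.
We have just seen that \(m(1)=0\).
The set of such classes is \(\mathbb{G}\)-stable, so \((g.m)(1)=0\) for all \(g\).
As the determinant is surjective, (2) gives \(m=0\).
\end{proof}

We regard \(s_\qq\) as a map of spectra \(\tmf\to R\otimes\qq\).

\begin{proposition}\label{prop:v1}
For each \(x\in MU_*\tmf\), some \(v_1\)-power multiple of \(s_\qq(x)\) lies in the image of \(MU_*R\to MU_*R\otimes\qq\).
\end{proposition}
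\begin{proof}
We first work with uncompleted \(E\)-homology.
Let \(x\in E_0\tmf\), and choose \(x'\in E_0R\) with rational image \(2^ns_\qq(x)\).
The Chern character of the \(E\)-theoretic class \(p_j\) lies in the ideal generated by the ordinary classes \(p_j,p_{j+1},\ldots\).
Hence \(x'\) pairs to zero with \(\tau_W\pp\).
Each \(g.\tau_W\) factors through \(\tmf\), so \(\langle x',g.\tau_W\rangle\in2^nE_0\).
By Proposition~\ref{prop:dense}, all characteristic numbers of \(x'\) are divisible by \(2^n\).
In particular, so is its image in the free module \(E_0BU\) under the Thom isomorphism and complexification.

Now \(K(1)_*B\cong K(1)_*BSpin\) is even and injects into \(K(1)_*BU\), since \(K(\zz,3)\) is \(K(1)\)-acyclic and the \(K\)-theory of \(BSpin\) is topologically generated by Pontryagin classes \cite{ABP,KLW}.
Let \(E'=v_1^{-1}E\).
As \(E'/2\) is a sum of suspensions of \(K(1)\), induction on \(n\) shows that \(B\to BU\) is injective on \(E'/2^n\)-homology.
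Thus \(x'\) is divisible by \(2^n\) in \(E'_0R\).

Let \(Q\) be the image of \(MU_*\tmf\) in the cokernel of \(MU_*R\to MU_*R\otimes\qq\).
It is an \(MU_*MU\)-comodule, and we have shown that \(E'_*\otimes_{MU_*}Q=0\).
Since \(E'\) is Landweber exact of height one, \(Q\) is \(v_1\)-power torsion \cite{HS}.
\end{proof}

\section{The equivariant section}\label{sec:real}

\subsection{Real cells}
\begin{lemma}\label{lem:X}
There is a \(C_2\)-spectrum \(X\) with cells \(S^{m\rho}\), \(m=0,1,2,3,3,4,5,6\), and \(H^*X\cong\cA(2)/\!/\cE\).
The spectrum \(\Sigma^{6\rho}DX\) has the same properties.
Both admit unital equivariant maps to \(MU\), and \(\tmf\otimes X\simeq k\) equivariantly.
\end{lemma}
\begin{proof}
We make the construction of \(DA(1)\) \cite{HR,Mat} equivariant.
The Hopf maps \(\eta\in\pi_{\rho-1}\) and \(\nu\in\pi_{2\rho-1}\) satisfy \(\eta\nu=0\), by realization of the motivic relation \cite{DI}.
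So there is a complex \(Y=S^0\cup_\eta e^\rho\cup_\nu e^{3\rho}\).
Let \(e\in\zz_{(2)}[\Sigma_3]\) be a primitive idempotent for the two-dimensional representation, and put \(X=\Sigma^{-\rho}eY^{\otimes3}\).

Up to a shift, \(H^*X\) is the eight-dimensional Steinberg module of \(GL(H^*Y)\).
The operations \(Sq^2\) and \(P_2^1\) act on \(H^*Y\) as root elements, hence freely on \(H^*X\).
So \(H^*X\) is free of rank one over \(\cA(2)/\!/\cE\), and so is its dual.
The cell filtration of \(Y^{\otimes3}\) induces a filtration of \(X\) by retracts of sums of spheres \(S^{m\rho}\).
Such retracts are again sums of spheres, since the \(2\)-complete Burnside ring is local.

The maps to \(MU\) exist because \(\pi_{m\rho-1}MU=0\) \cite{HK}.
The Real orientation of \(k\) then gives a map \(\tmf\otimes X\to k\), which is an isomorphism in cohomology.
\end{proof}

Let \(W=R\otimes MU\), a \(C_2\)-equivariant \(\mathbb{E}_\infty\)-ring.

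\begin{lemma}\label{lem:realclasses}
Every comodule primitive of \(\cC\otimes H_*MU\subset H_*W\) is the Hurewicz image of a Real class.
In particular, each \(c\in\cC\) is the image of a Real class \(\tilde c\) under \(W\to R\otimes H\).
\end{lemma}
\begin{proof}
Consider the product \(\xi\) of the three reduced Real Hopf bundles over \((\mathbb{CP}^\infty)^3\).
It is pulled back from the smash product, whose reduced Borel construction is \(5\)-connected.
So the underlying real bundle has an equivariant string structure, and we get an equivariant map from the Thom spectrum of \(\xi\) to \(R\).
Let \(T\) be the sum of the tensor powers of this Thom spectrum.
The image of \(H_*T\to H_*R\) is \(\cC\), because \(H_*(\mathbb{CP}^\infty)^3\) generates \(H_*BU\langle6\rangle\) \cite{AHS}.

By the Real Thom isomorphism \(T\otimes MU\) is free on Real classes, so every primitive in its homology comes from a Real class.
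Finally, taking primitives of \(-\otimes H_*MU\) is exact on evenly graded comodules.
\end{proof}

\begin{lemma}\label{lem:V}
There is an equivariant \(W\)-module \(V_R\) under \(W\) with \(H_*V_R=H_*k\otimes N\), such that the composite \(R\otimes X\to W\to V_R\) is an equivalence.
The same holds with \(\Sigma^{6\rho}DX\) in place of \(X\).
\end{lemma}
\begin{proof}
By the shearing isomorphism, \((L\cap\cC)\otimes H_*MU\) is the tensor product of \(H_*BP\) with its algebra of primitives, which is polynomial.
As \(L\) is free over \(L\cap\cC\), the polynomial generators form a regular sequence in \(L\otimes H_*MU\), with quotient
\[L\otimes_{L\cap\cC}H_*BP=H_*k.\]
Lift them to Real classes by Lemma~\ref{lem:realclasses}, and let \(V_R\) be the quotient of \(W\) by these classes.
Both claims follow from Lemma~\ref{lem:alg} and the isomorphism \(H_*\tmf\otimes H_*X\cong H_*k\).
\end{proof}

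We put \(V_{\tmf}=\tmf\otimes_RV_R\simeq k\).
Note that \(R\otimes DX\simeq\Sigma^{-6\rho}V_R\) is a \(W\)-module, compatibly with its \(R\)-module structure.

\subsection{A realization criterion}
For a \(C_2\)-spectrum \(V\) let \(V^{(r)}=F(S(r\sigma)_+,V)^{hC_2}\).
Thus \(V^{(1)}\) is the underlying spectrum, and \(\lim_rV^{(r)}=V^{hC_2}\).

\begin{definition}
Let \(A\) be a spectrum with trivial action.
A \emph{formal map} \(x:A\to V\) is a compatible family of comodule maps \(x^{(r)}:H_*A\to H_*V^{(r)}\).
It is \emph{realizable} if it is induced by an equivariant map.
\end{definition}

\begin{proposition}\label{prop:realize}
Let \(A\) be \(S^0\), \(\tmf\), or \(R\), and let \(V\) be \(\Sigma^{m\rho}V_R\) or \(\Sigma^{m\rho}V_{\tmf}\).
A formal map \(x:A\to V\) is realizable if there is a homomorphism \(\varphi:F_*A\to F_*V\) such that:
\begin{enumerate}
\item \(\varphi\) reduces mod \(2\) to the map induced by \(x^{(1)}\) on \(Q_0\)-homology;
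\item the \(MU\)-linear extension \(\varphi:MU_*A\to\pi_*V\otimes\qq\) sends each class to one which has a \(v_1\)-power multiple in the image of \(\pi_*V\).
\end{enumerate}
In particular, \(x\) is realizable if \(x^{(1)}\) is induced by a map of underlying spectra.
\end{proposition}

The proof is in Appendix~\ref{sec:app}.
The proposition also applies to \(\Sigma^{16l}V_R\) and \(\Sigma^{16l}k\), since \(\Sigma^{16}R\simeq\Sigma^{8\rho}R\).

\begin{theorem}\label{thm:section}
There is an equivariant map \(s_{\mathbb{R}}:\tmf\to W\) inducing the formal map
\[H_*\tmf\xrightarrow{\ s\ }H_*R\longrightarrow H_*W^{(r)}.\]
\end{theorem}
\begin{proof}
Compose \(s\) with the unit \(R\to R\otimes X\simeq V_R\).
By Propositions~\ref{prop:integral} and~\ref{prop:v1}, the map \(s_\qq\) satisfies the hypotheses of Proposition~\ref{prop:realize} for this formal map.
Compose a realization with \(R\otimes X\to W\).
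\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The composite
\[k\simeq\tmf\otimes X\xrightarrow{s_{\mathbb{R}}\otimes1}W\otimes V_R\to V_R\simeq R\otimes X\xrightarrow{\tau_W\otimes X}k\]
is equivariant and nonzero on \(H_0\).
As \(H^*k\) is cyclic, it is an equivalence.
\end{proof}

\section{Splitting off the summands}\label{sec:summands}

\subsection{The spectrum \(M\)}
\begin{construction}\label{cons:M}
The ring \(\pi_*k^{tC_2}\) is a graded field, Laurent polynomial over \(\ff_2\) on a class of degree \(8\) \cite{HK,GrM}.
So the ring map \(k^{tC_2}\to H^{tC_2}\) has a \(k^{tC_2}\)-linear retraction.
Composing it with \(H\to H^{tC_2}\) gives a unital \(\tmf\)-linear map \(\iota:H\to k^{tC_2}\).
Define
\[M'=k^{hC_2}\times_{k^{tC_2}}H .\]
There is a cofiber sequence of \(\tmf\)-modules
\begin{equation}\label{eq:cof}
\Sigma^{-1}H\xrightarrow{\ \delta\ }k_{hC_2}\longrightarrow M'\longrightarrow H,
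\end{equation}
so \(M'\) is connective of finite type.
Mapping to \(\pi_0k\) shows that \(\pi_0M'=\zz_2\), generated by the unit, and that the generator of \(\pi_0k_{hC_2}\) maps to \(2\).

We let \(M\) be an indecomposable summand of \(M'\) with \(H_0M\neq0\).
It exists, and its endomorphism ring is local, by \cite{AK}.
In particular, a self-map of \(M\) which is nonzero on \(H_0\) is an equivalence.
\end{construction}

\begin{lemma}\label{lem:K2}
We have \(L_{K(2)}M\simeq L_{K(2)}M'\simeq L_{K(2)}\TMF_0(3)\), and \(\pi_4M\otimes\qq\neq0\).
\end{lemma}
\begin{proof}
The second equivalence follows from \eqref{eq:cof} and \(K(2)\)-local Tate vanishing.
The target is \(E^{hG}\) for a finite group \(G\) which surjects onto \(\mathbb{G}/S\), where \(S\) is the pro-\(2\) group of strict automorphisms \cite[\S1.2]{Tok}.
Hence the \(S\)-invariants of \(K_0E^{hG}=C^0(\mathbb{G}/G,\ff_4)\) are one-dimensional.
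Every nonzero summand has nonzero invariants, so \(E^{hG}\) is indecomposable.
Since \(M\) carries the unit, its complement in \(M'\) is \(K(2)\)-acyclic.
The last claim follows because the modular form \(a_1^2\) is a class in \(\pi_4M'\otimes\qq\) with nonzero \(K(2)\)-localization.
\end{proof}

\subsection{Projections}
The reduction of \(P\in\cJ\) is \(w_8^2\) times a monomial in \(w_8^4,w_{16}^8,w_{24}^8,\ldots\).
By Lemma~\ref{lem:low}, and since \(\cA(2)\) acts trivially on eighth powers, it is killed by the augmentation ideal of \(\cA(2)\).
We also write \(P\) for the corresponding class in \(H^*R\).

\begin{proposition}\label{prop:proj}
For \(P\in\cJ\), the class \(P:R\to\Sigma^{|P|}H\) lifts to a map \(\pi_P:R\to\Sigma^{|P|}M'\).
\end{proposition}
\begin{proof}
The class \(P\) determines a comodule map \(H_*R\to\Sigma^{|P|}H_*\tmf\), and hence a formal map \(R\to\Sigma^{|P|}k\).
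Its underlying map is induced by the Thom class times the same monomial in the Pontryagin classes of the complex oriented theory \(k\).
Proposition~\ref{prop:realize} gives a map \(R\to\Sigma^{|P|}k^{hC_2}\).

Maps to \(H^{hC_2}\) are detected in homology, so the composite to \(\Sigma^{|P|}H^{hC_2}\) is \(P\) followed by \(H\to H^{hC_2}\).
Applying the retraction of Construction~\ref{cons:M}, we see that the composite to \(\Sigma^{|P|}k^{tC_2}\) is \(\iota\circ P\).
This gives the lift.
\end{proof}

\subsection{Inclusions}
Let \(Z=(S^{8\rho}\otimes X)_{hC_2}\).
Then \(\tmf\otimes Z\simeq\Sigma^{16}k_{hC_2}\) as \(\tmf\)-modules.
Maps \(Z\to R\) are the same as classes in
\[\pi_{8\rho}(R\otimes DX)=\pi_{14\rho}V_R,\]
and the corresponding formal maps are the \(\cA(2)\)-linear maps \(H_*Z\to N\).
Let \(e_4\in H_{20}Z\) be the image of the \(4\)-cell of \(X\).

\begin{lemma}\label{lem:f}
There is a map \(f:Z\to R\) such that the induced map \(\bar f:H_*Z\to N\) vanishes above degree \(30\), and \(\langle q,f_*e_4\rangle=1\).
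\end{lemma}
\begin{proof}
Lemma~\ref{lem:realclasses}, applied to \(z_{14}^2\), gives a class in \(\pi_{14\rho}V_R\), and so a map \(f_0:Z\to R\).
The top cell of \(X\) is dual to the bottom cell of \(DX\).
So \(\bar f_0\) sends the top class of \(H_*\Sigma^{16}X\) to the generator \(z_{14}^2\) of \(N_{28}\).
As \(w_{14}^2=Sq^4Sq^4q\), the class \(q\) restricts nontrivially to \(\Sigma^{16}X\), that is, it is nonzero on \(e_4\).

By Lemma~\ref{lem:low}, the projection of \(N\) onto its part in degrees at most \(30\) is \(\cA(2)\)-linear.
Let \(\bar f\) be the composite of \(\bar f_0\) with this projection.
Since \(\Sigma^{16}X\) has dimension \(28\), the two formal maps have the same underlying map.
So \(\bar f\) is realizable by Proposition~\ref{prop:realize}.
\end{proof}

\begin{lemma}\label{lem:c}
For each \(P=p_4P'\in\cJ\) there are a comodule primitive \(c_P\in H_{|P'|}R\) and an equivariant map \(S^{|P'|}\to W\) realizing it, such that for all \(\hat P=p_4\hat P'\in\cJ\) of the same degree,
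\[\langle\hat P',c_P\rangle=\delta_{P,\hat P}.\]
\end{lemma}
\begin{proof}
For \(b\in H_*BO\) the class \(b^8\) lies in \(\cC\) and is \(\cA(2)\)-primitive.
The pairing of \(\hat P'\) with \(b^8\) is the pairing of its threefold Verschiebung with \(b\).
This Verschiebung is the corresponding monomial in \(w_1^4,w_2^8,w_3^8,\ldots\), and these monomials are linearly independent in \(H^*BO\).
So we can choose \(b\) such that \(b^8\) has the required pairings.

Let \(c_P\) be the comodule primitive with the same image in \(N\) as \(b^8\).
It has the same pairings, as \(\hat P'\in N^*\).
It defines a formal map \(S^{|P'|}\to V_R\), whose underlying map is realized by Lemma~\ref{lem:realclasses}.
Apply Proposition~\ref{prop:realize} and compose with \(V_R\simeq R\otimes X\to W\).
\end{proof}

\begin{proposition}\label{prop:incl}
For \(P\in\cJ\) there is a map \(\phi_P:\Sigma^{|P|}M'\to R\) such that, for all \(\hat P\in\cJ\) of the same degree, \(\langle\hat P,\phi_P(1)\rangle\equiv\delta_{P,\hat P}\) mod \(2\).
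\end{proposition}
\begin{proof}
Let \(n=|P|\).
The \(W\)-module structure on \(R\otimes DX\) gives an equivariant map
\[\Sigma^{n-16}\tmf\otimes S^{8\rho}\xrightarrow{(c_P\cdot s_{\mathbb{R}})\otimes f}W\otimes(R\otimes DX)\longrightarrow R\otimes DX .\]
It is adjoint to a map
\[\phi:\Sigma^nk_{hC_2}\simeq\Sigma^{n-16}\tmf\otimes Z\longrightarrow R.\]
The formal map induced by \(c_P\cdot s_{\mathbb{R}}\) factors through \(H_*R\).
Hence
\begin{equation}\label{eq:phi}
\phi_*(a\otimes z)=c_P\,s(a)\,f_*(z).
\end{equation}

\emph{Extending \(\phi\).}
By \eqref{eq:cof} the obstruction to extending \(\phi\) over \(\Sigma^nM'\) is \(\phi\circ\delta:\Sigma^{n-1}H\to R\).
By Margolis \cite{Mar} it is null if it is zero in homology, and by Lemma~\ref{lem:alg} we may test this after projecting to \(N\).
Both \(\delta_*\) and \(\phi_*\) are \(H_*\tmf\)-linear.
So, up to a shift by \(n-16\), the map to \(N\) factors as
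\[\Sigma^{15}\cA_*\longrightarrow\Sigma^{15}\cA(2)_*\longrightarrow H_*Z\xrightarrow{\ \bar f\ }N\xrightarrow{\ c_P\ }N .\]
The \(\cA(2)\)-module \(\Sigma^{15}\cA(2)_*\) is generated by its top class, which has degree \(38\).
There \(\bar f\) vanishes.
Let \(\phi_P\) be an extension.

\emph{Evaluating it.}
Let \(d\in\zz_2\) be the value of \(\hat P\) on the image under \(\phi\) of the bottom cell.
That cell is twice a generator of \(\pi_n\Sigma^nM'\), so we must show that \(d\equiv2\delta_{P,\hat P}\) mod \(4\).

The \(4\)-cell of \(X\) kills \(\nu\), so there is a unital map \(C\nu\to X\) hitting that cell.
Restrict \(\phi\) to \(\Sigma^nC\nu\), and let \(h\in H_{n+4}(R;\zz_2)\) be the image of the top cell.
By \eqref{eq:phi} it reduces to \(c_Pf_*(e_4)\).

On \(B\) we have \(p_1=0\), so the \(j\)th Pontryagin class in \(KU\) has Chern character \(p_j-\frac{j+1}{12}p_{j+1}+\ldots\).
The \(\hat A\)-class is \(1\) below degree \(8\).
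In \(\hat P\) the exponent of \(p_4\) is odd and all other exponents are divisible by \(4\).
So the \(KU\)-Thom class times the \(KU\)-version of \(\hat P\) has Chern character
\[\hat P+\tfrac1{12}\big(\epsilon\,p_5\hat P'+4\,\beta\big)+\ldots\]
with \(\epsilon\) odd and \(\beta\) integral.
The complex \(e\)-invariant of \(\nu\) is \(1/12\), and therefore
\[d\equiv2\,\langle(p_5/2)\hat P',h\rangle\pmod4.\]
By Lemma~\ref{lem:p5} this pairing reduces to \(\langle q\hat P',c_Pf_*e_4\rangle\).
The coproduct of \(\hat P'\) mod \(2\) involves no classes of degree between \(1\) and \(20\).
So the pairing equals \(\langle\hat P',c_P\rangle\langle q,f_*e_4\rangle=\delta_{P,\hat P}\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Restrict the \(\phi_P\) to \(M\) and project the \(\pi_P\) to \(M\).
There are finitely many \(P\) in each degree, so we obtain maps
\[\bigoplus_{P\in\cJ}\Sigma^{|P|}M\longrightarrow R\longrightarrow\bigoplus_{P\in\cJ}\Sigma^{|P|}M.\]
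View the composite as a matrix.
By Propositions~\ref{prop:proj} and~\ref{prop:incl}, its diagonal entries are nonzero on the bottom class, hence equivalences.
Each other entry is either a self-map which is zero on the bottom class, or a map between inequivalent indecomposables.
So these entries lie in the radical, and for every \(n\) the submatrix indexed by \(|P|\leq n\) is invertible.
The composite is therefore an equivalence in every range of degrees.
This gives the section, and Lemma~\ref{lem:K2} identifies \(L_{K(2)}M\).

It remains to compute \(H^*M\), for which we take \(P=p_4\).
By Lemmas~\ref{lem:alg} and~\ref{lem:low},
\[H^*R\cong\cA/\!/\cA(2)\ \oplus\ \Sigma^{16}\cA/\!/\cA(2)\ \oplus\ \Sigma^{20}\cA\otimes_{\cA(2)}N_9\ \oplus\ \cA\otimes_{\cA(2)}N^{\geq32}.\]
The summand \(H^*\Sigma^{16}M\) has a generator in degree \(16\), and one in degree \(20\) by Lemma~\ref{lem:K2}.
By the Krull-Schmidt theorem it contains copies of the two middle terms, which are cyclic.

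For the upper bound, the bottom class of \(H^*M\) is killed by the augmentation ideal of \(\cA(2)\).
So the image of \(H_*M\to H_*H\) is no larger than \(H_*\tmf\).
The kernel comes from \(H_*k_{hC_2}\), and \(\phi_{p_4}\) embeds it in the image of \(\phi_*\).
The map \(\bar f\) vanishes above degree \(30\), and also in degree \(16\) because \(d\) is even.
Hence that image lies in the dual of the third term.
\end{proof}

\appendix
\section{Proof of the realization criterion}\label{sec:app}
Let \(A\), \(V\), and \(x\) be as in Proposition~\ref{prop:realize}.
Write \(N_V=N\) or \(\ff_2\) according to whether \(V\) is a suspension of \(V_R\) or of \(V_{\tmf}\).
Up to this suspension, change of rings gives
\[\Ext_{\cA_*}(H_*A,H_*V)=\Ext_\cE(H_*A,N_V).\]

We work in \(H\)-synthetic spectra \cite{Pst}, and write \(\widetilde Y\) for the synthetic analogue of a spectrum \(Y\).
Bidegrees are (stem, Adams filtration), so that \(\tau\) has bidegree \((0,-1)\).
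If \(Y\) is bounded below and \(2\)-complete, then \(\widetilde Y\) is \(\tau\)-complete \cite[App.~A]{BHS}.
Moreover \([\widetilde A,\widetilde Y]_{0,0}=[A,Y]\), and \([\widetilde A,\widetilde Y/\tau]_{*,*}\) is the Adams \(E_2\)-term.

The fiber sequences \(\Sigma^{-r}V\to V^{(r+1)}\to V^{(r)}\) are short exact in homology, so they give fiber sequences of synthetic spectra.
Mod \(\tau\), and taking all \(RO(C_2)\)-suspensions together, the tower yields the \(a\)-Bockstein spectral sequence.
For \(MU\) it has
\[E_1=\Ext_{\cA_*}(\ff_2,H_*MU)[a,u^{\pm1}],\qquad|a|=-\sigma,\quad|u|=1-\sigma,\]
where Ext classes in stem \(2m\) are placed in degree \(m\rho\).
By Hu and Kriz \cite{HK}, see also \cite{Hil}, the \(v_j\) detect Real classes \(\bar v_j\) of filtration one, and
\begin{equation}\label{eq:HK}
d_1u=av_0,\qquad d_3u^2=a^3v_1,\qquad d_7u^4=a^7v_2.
\end{equation}
Here we take \(\bar v_0\) to be the class \(\tilde2\) with \(\tau\tilde2=2\).
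In \(W\), the string orientation of \(8\sigma\) lifts \(u^8\) to a unit.
So \(\omega_0=\tilde2\), \(\omega_1=u^8\bar v_1^8\), and \(\omega_2=u^{24}\bar v_2^8\) are integer graded elements of the tower of \(\mathbb{E}_\infty\)-rings \(\widetilde{W^{(r)}}\).
For \(I\subset\{0,1,2\}\) put
\[\bV_I=\lim_r\Big(\widetilde{V^{(r)}}[\omega_i^{-1}\mid i\in I]\Big)^\wedge_\tau ,\]
and let \(\bV_I^e\) be the term with \(r=1\).
An equivariant map \(A\to V\) is an element of \([\widetilde A,\bV_\emptyset]_{0,0}\), and a formal map is an element of \([\widetilde A,\bV_\emptyset/\tau]_{0,0}\).

For \(I\neq\emptyset\), Proposition~\ref{prop:marg} and Corollary~\ref{cor:bundle} give, up to the suspension,
\begin{equation}\label{eq:hom}
[\widetilde A,\bV_I^e/\tau]_{*,*}=\Hom_{\cO_I}\big(\cP_I(H_*A),\cP_I(N_V)\big).
\end{equation}
This is a flat \(\cO_I\)-module concentrated in even stems.
So \([\widetilde A,\bV_I^e]_{*,*}\) is even and \(\tau\)-torsion free, and its reduction mod \(\tau\) is \eqref{eq:hom}.
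The Real classes \(\tilde c\) of Lemma~\ref{lem:realclasses} give Real classes in \(MU\otimes A\) and in \(V\).
They represent generators of \(\cP_I(H_*A)\) and of \(\cP_I(N_V)\).

\begin{lemma}\label{lem:local}
Let \(I\neq\emptyset\).
Then \([\widetilde A,\bV_I]_{-1,*}=0\), and \([\widetilde A,\bV_I]_{0,*}\to[\widetilde A,\bV_I^e]_{0,*}\) is an isomorphism.
If \(0\in I\), then also \([\widetilde A,\bV_I]_{1,*}=0\).
\end{lemma}
\begin{proof}
We first work mod \(\tau\).
The \(a\)-Bockstein spectral sequence has \(E_1=\mathcal{H}[a,u^{\pm1}]\), where \(\mathcal{H}\) is the module \eqref{eq:hom}.
We claim that it is obtained by tensoring \(\mathcal{H}\) with the spectral sequence \(\cO_I[a,u^{\pm1}]\) whose differentials are \eqref{eq:HK}.
By flatness and the Leibniz rule, this holds as long as the classes of \(\mathcal{H}\) survive.

For \(A=S^0\) they are permanent cycles, since \(\mathcal{H}\) is generated by Real classes.
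In general, evaluation on the classes \(\tilde c\) maps the spectral sequence to a product of copies of the one for \(S^0\).
On \(\mathcal{H}\) this map is split injective, by projectivity of \(\cP_I(H_*A)\).
By induction it is then injective on each page, so the classes of \(\mathcal{H}\) survive.

The sequence \(v_0,v_1,v_2\) generates the unit ideal of \(\cO_I\), and each term is a nonzerodivisor modulo the previous ones.
It follows that \(E_8=E_\infty\), and that \(a^iu^j\mathcal{H}\) contributes only in the following cases:
\begin{itemize}
\item \(i=0\) and \(j\) is even, the contribution for \(j=0\) being all of \(\mathcal{H}\);
\item \(i\in\{1,2\}\) and \(4\mid j\), or \(3\leq i\leq6\) and \(8\mid j\), and in both cases \(0\notin I\).
\end{itemize}
The class \(a^iu^j\) has degree \(i+2j\) modulo \(\zz\rho\).
In the second case \(i+2j\) is congruent to one of \(1,\ldots,6\) mod \(8\).
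So all three claims hold mod \(\tau\).

The vanishing statements follow by \(\tau\)-completeness.
In stem \(0\) we then have a map of derived \(\tau\)-complete modules which is an isomorphism modulo \(\tau\) and has \(\tau\)-torsion free target.
Such a map is an isomorphism.
\end{proof}

\begin{lemma}\label{lem:family}
Under the hypotheses of Proposition~\ref{prop:realize}, the images of \(x\) in \([\widetilde A,\bV_I^e/\tau]_{0,0}\), for \(I\neq\emptyset\), lift to a compatible family of classes in \([\widetilde A,\bV_I^e]_{0,0}\).
\end{lemma}
\begin{proof}
Let \(G_I=\pi_{*,*}\bV_I^e\) and \(D_I=[\widetilde A,\bV_I^e]_{*,*}\).
By \eqref{eq:hom} these groups embed in \(G_{012}\) and \(D_{012}\), and the same is true mod \(\tau\).
We have the following facts.
\begin{enumerate}
\item If \(g\in G_{012}\) and \(\tau g\in G_I\), then \(g\in G_I\).
\item \(G_{02}\cap G_{12}=G_2\).
\item An element of \(D_{012}\) lies in \(D_I\) if its values on all the \(\tilde c\) lie in \(G_I\).
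\end{enumerate}
The first restates injectivity mod \(\tau\).
The other two hold mod \(\tau\) by Corollary~\ref{cor:bundle}, and follow by successive approximation using the first.

After inverting \(\tilde2\), the Adams spectral sequence becomes the Bockstein spectral sequence.
For \(A\) and \(V\) it collapses, as their \(Q_0\)-homology is even.
So the part of \(D_0\) in bidegree \((0,0)\) is \(\Hom(F_*A,F_*V)\), and reduction mod \(\tau\) is passage to \(Q_0\)-homology.
By the first hypothesis, \(\varphi\) is an element of \(D_0\) lifting \(x\).

By the second hypothesis, \((\tau\bar v_1)^n\varphi(\tilde c)\) comes from \(\pi_*V\) for some \(n\), and so lies in \(G_1\).
As \(\bar v_1\) is invertible on \(G_1\), fact (1) gives \(\varphi(\tilde c)\in G_1\).
It also lies in \(G_0\), hence in \(G_2\) by (2).
By (3), \(\varphi\) lies in every \(D_I\).
It lifts \(x\) for every \(I\), because it does so for \(I=\{0,1,2\}\).
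\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:realize}]
The obstruction to realizing \(x\) is its Bockstein \(\beta(x)\in[\widetilde A,\bV_\emptyset]_{-1,2}\).
Let \(\Phi\) be the fiber of
\[\bV_\emptyset\longrightarrow\check\bV:=\lim_{I\neq\emptyset}\bV_I .\]
Mod \(\tau\) and at the stage \(r=1\), the groups of maps from \(\widetilde A\) to \(\Phi\) are the homology of
\[\Hom\big(H_*A,\;N_V\otimes\cO/(v_0^\infty,v_1^\infty,v_2^\infty)\big),\]
with filtration raised by \(3\).
So they vanish in filtration at least \(1\).
The same then holds at each finite stage \(r\), and by \(\tau\)-completeness it holds before reducing mod \(\tau\).
By the Milnor sequence, \([\widetilde A,\Phi]_{*,s}=0\) for \(s\geq2\).
Hence it suffices to show that \(\beta(x)\) vanishes in \(\check\bV\).

For \(I\neq\emptyset\) consider the cofiber sequence of mapping spectra
\[\mathcal{F}'_I\xrightarrow{\ \tau\ }\mathcal{F}_I\longrightarrow\mathcal{F}''_I,\qquad\mathcal{F}_I=\mathrm{map}(\widetilde A,\bV_I),\quad\mathcal{F}''_I=\mathrm{map}(\widetilde A,\bV_I/\tau).\]
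By Lemma~\ref{lem:local} the first map is injective on \(\pi_0\).
So the Postnikov truncations in degrees at most \(0\) still form a cofiber sequence.

The limit over \(I\) has cohomological dimension two, and \(\pi_1\mathcal{F}'_{012}=0\) by Lemma~\ref{lem:local}.
Therefore
\[\pi_{-1}\lim_I\mathcal{F}'_I\longrightarrow\pi_{-1}\lim_I(\mathcal{F}'_I)_{\leq0}\]
is injective.
The image of \(\beta(x)\) in the target is the boundary of the image of \(x\) in
\[\pi_0\lim_I(\mathcal{F}''_I)_{\leq0}=\lim_I\pi_0\mathcal{F}''_I .\]
By Lemmas~\ref{lem:local} and~\ref{lem:family}, this element lifts to \(\lim_I\pi_0\mathcal{F}_I=\pi_0\lim_I(\mathcal{F}_I)_{\leq0}\).
So its boundary is zero, and \(\beta(x)=0\).
\end{proof}

\end{document}
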